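\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\rA}{\mathrm{A}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\rM}{\mathrm{M}}
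\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Chow rings of the moduli spaces of sheaves on Poisson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Chow ring; Moduli space of sheaves; Mumford relations; Stable pairs}
\subjclass[2020]{14C15, 14D20, 14J28, 14J60.}

\begin{abstract}
Chung and Moon presented the Chow ring of the moduli space of stable plane sheaves with Hilbert polynomial $4m+1$. We prove that relations of Mumford's type present the Chow ring and the cohomology ring in two general situations: moduli stacks of semistable sheaves on any surface, provided $\Ext^2$ vanishes between their members, and projective moduli spaces of stable sheaves on K3 and abelian surfaces. The Chow rings need not be finite-dimensional. The presentation holds over $\ZZ$ on rational surfaces, and in cohomology for fine moduli spaces on K3 surfaces. On the plane it is given by explicit polynomials for every Hilbert polynomial $dm+\chi$. An example shows that the statement fails without a hypothesis on $\Ext^2$.
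\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Introduction}
Let $(S,H)$ be a smooth polarized projective surface. Fix a class $v=(r,c_1,ch_2)$ with $c_1\in\mathrm{NS}(S)$. Let $\fM$ be the stack of Gieseker semistable sheaves of class $v$, assumed nonempty, and let $\rM$ be its moduli space. If all members of $\fM$ are stable, the rational Chow ring of $\fM$ is a polynomial ring in one variable over that of $\rM$. For plane sheaves with Hilbert polynomial $dm+\chi$ we write $\fM(d,\chi)$ and $\rM(d,\chi)$.

Chung and Moon (\cite{CM17}) found generators and relations for the rational Chow ring of $\rM(4,1)$ by passing through a space $\rM^+$ of stable pairs. Pi and Shen (\cite{PS23}) found minimal generators for all coprime $(d,\chi)$. Kononov, Lim, Moreira and Pi (\cite{KLMP24}) computed the rational rings of $\fM(d,\chi)$ for $d\le4$, and those of $\rM(5,1)$ and $\rM(5,2)$. Most of their relations follow Mumford's principle that a vector bundle has no Chern classes above its rank. Relations of this kind are complete for the cohomology of moduli of bundles on curves (\cite{Kir92,EK04}) and for fine quiver moduli (\cite{Fra15}). The list in \cite{KLMP24}, however, is incomplete for $\rM(5,1)$. Its authors ask for a geometric source of the missing relations and for an analogue of the theorem of Earl and Kirwan.

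Generators are known far beyond the plane. Tautological classes generate the cohomology of smooth projective moduli spaces of torsion-free sheaves on Poisson surfaces (\cite{ES93,Bea95,Mar02,Mar07}). On K3 and abelian surfaces they also generate the Chow ring, once cycles on the powers of $S$ are allowed as coefficients (\cite{MZ20,Bul20}). This is the natural range for the following question.

\begin{problem}
Determine all relations among the tautological classes of $\fM$.
\end{problem}

\subsection{Main result}
We work under either of two hypotheses.
\begin{enumerate}
\item[(A)] $\Ext^2(F,F')=0$ for all $F,F'\in\fM$.
\item[(B)] $S$ is a K3 or an abelian surface, and every member of $\fM$ is stable.
\end{enumerate}
By Serre duality, (A) holds whenever $r>0$ and $K_S\cdot H<0$. In particular it holds in positive rank on every Poisson surface which is not symplectic. It also holds for one-dimensional sheaves on del Pezzo surfaces. Strictly semistable sheaves are allowed in (A).

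The \emph{descendent ring} $\Lambda$ consists of formal integrals
\[
\int_{S^m}\gamma\cdot ch_{k_1}(\FF_1)\cdots ch_{k_m}(\FF_m),
\]
where $\gamma$ is a class on $S^m$ and $\FF_i$ stands for the universal sheaf on the $i$-th factor (Section \ref{ssec:descendent}). In cohomology it is the free graded-commutative algebra on the K\"unneth components of $ch(\FF)$ of positive degree.

A \emph{test family} is a family $T$ of complexes on $S$ such that $\Ext^i(T_b,F)=0$ for all $i\ne0$, all $b$ and all $F\in\fM$. Its base is a smooth projective variety $B$, or an affine bundle over one. Then $\RHom(T,\FF)$ is a vector bundle, so
\[
\int_B g\cdot c_k\big(\RHom(T,\FF)\big),\qquad k>\chi(T_b,v),
\]
is a relation for every coefficient $g$. Let $J\subset\Lambda$ be the ideal of these \emph{Mumford relations} (Definition \ref{def:Mumford}).

\begin{theorem}[Theorems \ref{thm:A} and \ref{thm:B}]\label{thm:main}
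Assume {\rm(A)} or {\rm(B)}. With rational coefficients,
\[
\rA^*(\fM)\cong\Lambda/J,
\]
and the same holds in cohomology. Finitely many test families suffice to generate $J$. They are three families of vector bundles, together with universal stable pairs in case {\rm(A)}, or three extensions of the universal stable pair in case {\rm(B)}.
\end{theorem}

On K3, abelian and irrational ruled surfaces the ring $\rA^*(\rM)$ is in general infinite-dimensional, so it cannot be recovered from intersection numbers and Poincar\'e duality. On K3 and abelian surfaces, moreover, an inequality of slopes never forces both $\Hom$ and $\Ext^2$ to vanish. Thus the construction of generalized Mumford relations in \cite{EK04,KLMP24} is not available there.

With Chern classes of K-theoretic K\"unneth factors as generators, as in \cite{Mar07}, no denominators are needed.

\begin{theorem}[Theorems \ref{thm:Zrational} and \ref{thm:ZK3}]
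The Mumford relations present
\begin{enumerate}
\item $\rA^*(\fM,\ZZ)$, if $S$ is rational and {\rm(A)} holds;
\item $\rH^*(\fM,\ZZ)$, if $S$ is a K3 surface, {\rm(B)} holds and $\chi(\rK(S),v)=\ZZ$.
\end{enumerate}
\end{theorem}

On the plane the presentation takes the following form. After twisting, assume $\chi>d(d+1)/2$, and put $n=\gcd(d,\chi)$. Let $X_0,X_1,X_2$ be sets of $\chi-d$, $2\chi-d$, $\chi$ variables. For $1\le k\le n$, let $Y_j$ be a set of $\frac kn|X_j|$ further variables. For $0\le i\le2$, put
\[
\Omega_{k,i}=\frac{[0,1]^3\,[1,2]^3}{[0,0]\,[1,1]\,[2,2]\,[0,2]^6}\prod_{x\in X_i}(\xi+x),
\qquad [a,b]:=\prod_{y\in Y_a,\,x\in X_b}(\xi+x-y),
\]
and expand in descending powers of $\xi$.

\begin{corollary}[Section \ref{ssec:plane}]\label{cor:plane}
The ring $\rA^*(\fM(d,\chi),\ZZ)$ is the ring of integer polynomials symmetric in each $X_j$, modulo the coefficients of the negative powers of $\xi$ in
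\[
\int_{k,i}g\,\Omega_{k,i},\qquad 1\le k\le n,\quad 0\le i\le2.
\]
Here $g$ runs over the integer polynomials symmetric in each $Y_j$, and $\int_{k,i}$ is the finite sum \eqref{eqn:trees}. If $n=1$, then $\rA^*(\rM(d,\chi),\ZZ)$ is the further quotient by $\sum_ja_j\sum_{x\in X_j}x$, for any integers with $\sum_j a_j|X_j|=1$.
\end{corollary}

For $d=4$ and $\chi\equiv1\pmod4$ this is an integral form of the ring computed in \cite{CM17}. Corollary \ref{cor:K3curves} gives an explicit version for sheaves supported on curves in a K3 surface, for instance on the plane sections of a very general quartic surface.

It is natural to hope that the Mumford relations are complete for every surface and every $v$. In cohomology this is false, already on a rational surface (Proposition \ref{prop:counter}). We do not settle the case of strictly semistable sheaves on K3 and abelian surfaces. Our relations are not minimal. Unlike those of \cite{EK04} they are also not inductive, since they involve integrals over pairs of class $v$ itself. We evaluate these integrals only in the cases treated in Section \ref{sec:curves}.

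\subsection{Idea of proof}
The known proofs of tautological generation write the diagonal as a Chern class of $-\RHom(F,F')$ (\cite{ES93,Bea95,Mar02}). We let $F$ be an actual family of sheaves and replace $F'$ by the formal sheaf $\FF$, on which only the Mumford relations are imposed. The aim is to show that the resulting class still behaves like a diagonal, in that it annihilates $f-f(F)$ for every $f\in\Lambda$. If $f$ vanishes on $\fM$, integration then gives $f\in J$.

Let $P$ be a sufficiently negative bundle. Modifying $F$ by a map $P\to F$ gives a test family over the projective bundle of $\Hom(P,F)$. By the projective bundle formula, its Mumford relations say that the Chern polynomials of $\Hom(P,\FF)$ and $\Hom(P,F)$ agree on the formal diagonal. Strictly semistable sheaves produce error terms. We locate these on the fixed loci of a master space of pairs and push them into arbitrarily high degree. In case (B), a second modification by a map $F\to P[2]$ removes $\Ext^2$.

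\subsection{Stream of this paper}
Section \ref{sec:relevant} sets up the rings and the spaces of pairs. Section \ref{sec:criterion} contains the projective bundle argument, which Sections \ref{sec:A} and \ref{sec:B} apply to cases (A) and (B). Section \ref{sec:Z} treats integral coefficients. Section \ref{sec:curves} contains the explicit formulas and the counterexample.

\subsection*{Notation}
The ground field is $\CC$. Smooth varieties are pure-dimensional but may be disconnected. Pull-backs are usually suppressed.
\begin{itemize}
\item $h^*$: either the rational Chow ring, or rational cohomology with degrees halved. For quotient stacks the equivariant theory is meant (\cite{EG98}).
\item $\int_B$: push-forward along a projection which forgets a smooth projective factor $B$.
\item $\Res$: the coefficient of $\xi^{-1}$ in a Laurent series in $\xi^{-1}$.
\end{itemize}

\section{Relevant rings and moduli spaces}\label{sec:relevant}

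\subsection{The descendent ring}\label{ssec:descendent}
Fix $s_0\in S$. Let $\Pic$ be the component of the Picard scheme of $S$ labelled by $c_1$, and let $\cP$ be the Poincar\'e bundle on $\Pic\times S$ which is trivial along $\Pic\times\{s_0\}$. For a smooth variety or quotient stack $B$, consider the coinvariants
\[
\bigoplus_{m\ge0}\Big(h^*(B\times\Pic\times S^m)[u,z_1,\dots,z_m]\Big)_{\mathfrak S_m},\qquad \deg u=\deg z_i=1.
\]
This is a graded ring: the $m$-th and $m'$-th summands are multiplied on $B\times\Pic\times S^{m+m'}$. Let $t$ be the element $1$ of the summand $m=1$. Define $\Lambda(B)$ to be the quotient by $t-ch_2$, and put $\Lambda=\Lambda(\mathrm{pt})$. All degrees are nonnegative, and $\Lambda^0=\QQ$.

Let $F$ be a family of members of $\fM$ over a smooth base $Y$. It gives a map $Y\to\Pic$, and $\det F=\cP\otimes N$ for a line bundle $N$ on $Y$. \emph{Evaluation at $F$} is the ring homomorphism $\Lambda(B)\to h^*(B\times Y)$, $f\mapsto f(F)$, defined by
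\[
u\mapsto c_1(N),\qquad \gamma\,z_1^{j_1}\cdots z_m^{j_m}\mapsto\int_{S^m}\gamma\prod_i ch_{j_i+2}(F_i).
\]
Let $I$ be the kernel of the evaluation $\Lambda\to h^*(\fM)$ at the universal sheaf. Then $f(F)=0$ for every $f\in I$ and every family $F$.

Define
\[
ch(\FF):=r+\big(c_1(\cP)+u\big)+\sum_{j\ge0}[\Delta_S]\,z_1^j\ \in\ \prod_k\Lambda^k(S).
\]
It evaluates to $ch(F)$. For a perfect complex $T$ on $B\times S$, let $c_k[T]\in\Lambda^k(B)$ be the Chern classes attached to the formal Chern character $\int_Sch(T^\vee)\,ch(\FF)\,td(S)$. Its rank is $\chi[T]:=\chi(T_b,v)$, which we assume constant. By Grothendieck--Riemann--Roch, $c_k[T]$ evaluates to $c_k(\RHom(T,F))$, where $\RHom$ is taken along $S$. Put
\[
e_\xi[T]:=\sum_{k\ge0}c_k[T]\,\xi^{\chi[T]-k}.
\]
This series is multiplicative in exact triangles. For a line bundle $L$ on $B$,
\begin{equation}\label{eqn:twist}
e_\xi[T\otimes L]=e_{\xi+\ell}[T],\qquad \ell=-c_1(L).
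\end{equation}

\subsection{Mumford relations}
Suppose that we are given homogeneous classes $a_i\in\Lambda(B_i)$, with each $B_i$ smooth and projective. The \emph{quotient of $\Lambda$ by these classes} is the collection of rings
\[
\cR(Y):=\Lambda(Y)\Big/\sum_i\int_{B_i}a_i\cdot\Lambda(B_i\times Y).
\]
Using the diagonal of $B_i$, we see that $a_i=0$ in $\cR(B_i)$.

\begin{lemma}\label{lem:formal}
The rings $\cR(Y)$ have pull-backs and proper push-forwards. They satisfy homotopy invariance and the projection, self-intersection and projective bundle formulas, and $\cR(Y\times B\Gm)=\cR(Y)[\ell]$. For a smooth closed $Z\subset Y$, the sequence $\cR(Z)\to\cR(Y)\to\cR(Y\setminus Z)$ is exact.
\end{lemma}

\begin{proof}
The group $\cR(Y)$ is the cokernel of a map between direct sums of groups $h^*(Y\times X)$, with $X$ smooth and projective. The map is given by correspondences which do not depend on $Y$. This proves everything except exactness. For Chow groups, exactness holds because the localization sequence is right exact and right exactness passes to cokernels. In cohomology, $\cR(Y)=\rH^*(Y)\otimes\cR(\mathrm{pt})$ by the K\"unneth formula, and we use the Gysin sequence.
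\end{proof}

\begin{definition}\label{def:Mumford}
Let $B$ be smooth and projective, and let $\widetilde B\to B$ be a torsor under a vector bundle, possibly of rank zero. A \emph{test family} over $B$ is a perfect complex $T$ on $\widetilde B\times S$ with $\Ext^i(T_b,F)=0$ for all $i\neq0$, $b\in\widetilde B$ and $F\in\fM$. Its \emph{Mumford classes} are
\[
c_k[T]\in\Lambda(\widetilde B)=\Lambda(B),\qquad k>\chi[T].
\]
We define $J$ by $\Lambda/J=\cR(\mathrm{pt})$, where $\cR$ is the quotient of $\Lambda$ by all Mumford classes. A \emph{test bundle} is a test family which is a vector bundle on $B\times S$.
\end{definition}

Since $\RHom(T,F)$ is a vector bundle of rank $\chi[T]$, we have $J\subset I$. The Mumford classes of $T$ vanish in a quotient $\cR$ exactly when $e_\xi[T]$ becomes a polynomial in $\xi$.

We say that a finite set $\cT$ of test bundles \emph{expresses} $f\in\Lambda$ if $f$ is a sum of terms $\int_Z\gamma\cdot\mu$. Here $Z$ is a product of bases of members of $\cT$, $\gamma\in h^*(Z)$, and $\mu$ is a monomial in pull-backs of the classes $c_k[P]$ with $P\in\cT$.

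\begin{lemma}\label{lem:three}
There are test bundles $P^0,P^1,P^2$ over $S$ which express every element of $\Lambda$.
\end{lemma}

\begin{proof}
The family $\fM$ is bounded, so $\cO(-a)\boxtimes\cO(-b)$ is a test bundle for $b\gg0$. Choose an exact sequence
\[
0\to P^2\to P^1\to P^0\to\cO_{\Delta_S}\to0
\]
in which $P^0$ and $P^1$ are sums of such line bundles. Then $P^2$ is locally free, and $\Ext^i(P^2_s,F)=\Ext^{i+2}(\cO_s,F)=0$ for $i>0$. So $P^2$ is a test bundle. By Riemann--Roch for the diagonal,
\[
\int_S ch(\cO_{\Delta_S}^\vee)\,ch(\FF)\,td(S)=e^{-K_S}ch(\FF).
\]
Hence each $ch_k(\FF)$ is a polynomial in the $c_i[P^j]$ with coefficients in $h^*(S)$.

It remains to write every element of $\Lambda$ as a sum of integrals $\int_{S^m}\gamma\prod ch_{k_i}(\FF_i)$ with $\gamma\in h^*(S^m)$. The variables $z_i$ are of this kind by definition. So are $u=\int_S[s_0]\,ch_1(\FF)$ and $c_1(\cP)=ch_1(\FF)-u$. Now consider a class on $\Pic\times S^m$, and choose an origin in $\Pic$. The Fourier transform is an invertible correspondence (\cite{Bea83}), so the class has the form $\int_{\mathrm{Alb}(S)}\gamma\,e^{\wp}$, where $\wp$ is the Poincar\'e class and $\gamma\in h^*(\mathrm{Alb}(S)\times S^m)$. For large $n$ the sum of the Albanese maps $\sigma:S^n\to\mathrm{Alb}(S)$ is surjective, so $\sigma_*\eta=1$ for some $\eta$. The class therefore equals $\int_{S^n}\eta\,\sigma^*(\gamma\,e^\wp)$. Finally, $\sigma^*\wp$ is $\sum_ic_1(\cP_i)$ plus a class from $S^n$.
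\end{proof}

\subsection{Moduli spaces of stable pairs}
Let $W$ be the set of classes of direct summands of members of $\fM$, including $0$ and $v$. It is finite by boundedness. If $w\in W$, then $v-w\in W$, so every semistable sheaf of class $w$ is a summand of a member of $\fM$. Under (A) it follows that $\Ext^2$ vanishes between all semistable sheaves with classes in $W$. Under (B), $W=\{0,v\}$.

Call a subsheaf of a semistable sheaf \emph{tight} if it is zero or has the same reduced Hilbert polynomial. Kernels and images of maps between semistable sheaves with classes in $W$ are tight. Let $P$ be a test bundle over $B$, and let $w\in W$. A \emph{stable pair} is a map $s:P_b\to G$, with $G$ semistable of class $w$, which factors through no proper tight subsheaf. Let $\rM^+_P(w)$ be the moduli space of such pairs (cf. \cite{LP93,JS12}), and let
\[
\II=[P\to G]
\]
be the universal complex, placed in degrees $0$ and $1$. For $w=0$ we have $\rM^+_P(0)=B$ and $\II=P$.

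\begin{lemma}\label{lem:pairs}
Assume {\rm(A)} or {\rm(B)}.
\begin{enumerate}
\item The space $\rM^+_P(w)$ is smooth and projective, and it carries a universal pair.
\item For $F\in\fM$ and a stable pair, $\Ext^i(\II,F)=0$ for $i\ne0,1$, and $\Ext^1(\II,F)=\Ext^2(G,F)$.
\item Under {\rm(A)}, $\II$ is a test family, and $\dim\rM_P^+(w)=\dim B+\chi(P_b,w)-\chi(w,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\neq0$. Write the stack of semistable sheaves of class $w$ as $[R/\mathrm{GL}_n]$, with $R$ open in a Quot scheme and with projective good quotient $\rM(w)$ (\cite[Chapter 4]{HL10}). The scheme $R$ is smooth, by the vanishing of $\Ext^2$ in case (A) and by \cite{Muk84} in case (B).

The total space of the vector bundle $\Hom(P,G)$ on $B\times R$ is affine over $B\times\rM(w)$. This product is also its good quotient, since the center of $\mathrm{GL}_n$ scales the fibers. Take the relative GIT quotient for the determinant character, which is projective over $B\times\rM(w)$. A one-parameter subgroup with a limit is a weighted filtration of $G$ by tight subsheaves whose nonnegative part contains the image of $s$. By the Hilbert--Mumford criterion, the semistable points are exactly the stable pairs, and all of them are stable. A map $\varphi:G\to G$ with $\varphi s=0$ has a tight kernel containing the image of $s$, so $\varphi=0$. Thus stabilizers are trivial, and (1) follows.

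The same argument shows that $\Hom(G,F)\to\Hom(P_b,F)$ is injective. So (2) follows from the triangle $\II\to P_b\to G$, and (3) is then immediate.
\end{proof}

\section{A criterion via projective bundles}\label{sec:criterion}

Let $\cT$ be a finite set of test bundles, and let $\cR$ be a quotient of $\Lambda$ in which their Mumford classes vanish. Let $F$ be a family of members of $\fM$ over a smooth projective variety $Y$. For $P\in\cT$ with base $B$, let $V_P=\Hom(P,F)$, a vector bundle on $Y\times B$. Let $\PP_P$ be either the bundle of lines in $V_P$ or the bundle of its one-dimensional quotients. Write $L$ for the tautological subbundle or quotient bundle, respectively.

\begin{proposition}\label{prop:key}
Let $\omega\in\cR(Y)((\xi^{-1}))$. Suppose that
\begin{equation}\label{eqn:hyp}
\omega\cdot e_\xi[P\otimes L]\in\cR(\PP_P)[\xi]\qquad\text{for all }P\in\cT.
\end{equation}
Let $F_\xi$ be the family over $Y\times B\Gm$ obtained by twisting $F$ by the universal line bundle, whose first Chern class we call $-\xi$. If $\cT$ expresses $f\in\Lambda$, then
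\begin{equation}\label{eqn:conclusion}
\omega\cdot\big(f-f(F_\xi)\big)\in\cR(Y)[\xi].
\end{equation}
If moreover $f\in I$, then $\big(\int_Y\Res\omega\big)\cdot f=0$ in $\cR(\mathrm{pt})$.
\end{proposition}

\begin{proof}
Fix $P\in\cT$ and let $\rho=\chi[P]$. Consider the monic polynomials
\[
p(\ell)=\sum_{i=0}^\rho c_i[P]\,\ell^{\rho-i},\qquad q(\ell)=\sum_{i=0}^\rho c_i(V_P)\,\ell^{\rho-i}.
\]
For either kind of projective bundle, $\cR(\PP_P)=\cR(Y\times B)[\ell]/\langle q(\ell)\rangle$ with $\ell=-c_1(L)$. By \eqref{eqn:twist} and the vanishing of the Mumford classes of $P$,
\[
e_\xi[P\otimes L]=p(\xi+\ell)=p(\xi+\ell)-q(\ell).
\]
The last expression has degree less than $\rho$ in $\ell$, and $1,\ell,\dots,\ell^{\rho-1}$ is a basis of $\cR(\PP_P)$ over $\cR(Y\times B)$. So \eqref{eqn:hyp} says that $\omega\cdot(p(\xi+\ell)-q(\ell))$ is polynomial in $\xi$ when $\ell$ is regarded as a \emph{free} variable.

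Replace $\ell$ by $\ell-\xi$. The coefficients of $q(\ell-\xi)$ are the Chern classes of $\Hom(P,F_\xi)$. Hence
\[
\omega\cdot\big(c_i[P]-c_i[P](F_\xi)\big)\in\cR(Y\times B)[\xi]
\]
for $i\le\rho$. For $i>\rho$ both Chern classes vanish.

Let $Z$ be a product of bases. The elements of $\cR(Y\times Z)[\xi]$ whose product with $\omega$ is polynomial form an ideal. By the above, this ideal contains $\mu-\mu(F_\xi)$ for every monomial $\mu$ in the $c_i[P]$. Multiplying by $\gamma\in h^*(Z)$ and integrating over $Z$, we obtain \eqref{eqn:conclusion}. If $f\in I$, then $f(F_\xi)=0$, so $(\Res\omega)f=0$. Now integrate over $Y$.
\end{proof}

\section{Chow ring of $\fM$ in case (A)}\label{sec:A}

\begin{theorem}\label{thm:A}
Assume {\rm(A)}. Let $\cR$ be the quotient of $\Lambda$ by the Mumford classes of the universal pairs on $\rM^+_{P^j}(w)$, for $j=0,1,2$ and $w\in W$. Then evaluation induces an isomorphism $\cR(\mathrm{pt})\cong h^*(\fM)$. In particular, $I=J$.
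\end{theorem}

Choose $Q=\cO_S(-m)$ so that $F(m)$ is globally generated and has no higher cohomology for all $F\in\fM$. Then $\chi(Q,w)\ge1$ for all $w\in W\setminus\{0\}$. For $N\ge\chi(Q,v)$, put
\[
Y=\rM^+_{Q^{N}}(v),\qquad \KK=[Q^N\xrightarrow{s}F],\qquad n=\chi[\KK]=\dim Y.
\]

\subsection{The diagonal}
The next lemma is the argument of \cite{ES93,Bea95}, applied to pairs.

\begin{lemma}\label{lem:diagA}
We have $\int_Yc_n[\KK]=1$, and $\Lambda\to h^*(\fM)$ is surjective.
\end{lemma}

\begin{proof}
Write $(F,s)$ and $(F',s')$ for the two universal pairs on $Y\times Y$. The rank $n$ bundle $\Hom(\KK,F')$ has the section $\KK\to Q^N\xrightarrow{s'}F'$. Over an affine scheme mapping to $Y\times Y$, this section vanishes if and only if $s'=\varphi s$ for some $\varphi:F\to F'$. By the stability of $(F',s')$, such a map is surjective on each fiber, hence an isomorphism. So the zero scheme is the diagonal, and $[\Delta_Y]=c_n[\KK](F')$.

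It follows that every $a\in h^*(Y)$ is the evaluation of $\int_Ya\cdot c_n[\KK]\in\Lambda$. For $a=1$ this gives the first claim, because $\Lambda^0=\QQ$. The space $Y$ is open in the vector bundle $\Hom(Q,F)^N$ over $\fM$. On its complement the $N$ sections fail to span $\Hom(Q,F)$, so the complement has codimension at least $N-\chi(Q,v)+1$. Hence $h^k(\fM)=h^k(Y)$ for $N\gg k$, which gives the second claim.
\end{proof}

\subsection{A master space of pairs}
Fix $D>0$. Let $\cR_D$ be the further quotient of $\cR$ by all homogeneous classes $a\in\Lambda(B)$, with $B$ smooth and projective, such that $\deg a\ge\dim B+D$. Since no $\Lambda(B)$ has elements of negative degree, the map $\cR(\mathrm{pt})\to\cR_D(\mathrm{pt})$ is an isomorphism in degrees less than $D$. Choose $N$ so large that
\begin{equation}\label{eqn:N}
N\chi(Q,w)-\chi(v-w,w)\ge D\qquad\text{for all }w\in W\setminus\{0\}.
\end{equation}

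\begin{lemma}\label{lem:master}
Let $P$ be one of the $P^j$, and let $\PP_P\to Y\times S$ be the bundle of lines in $V_P$. Then
\[
e_\xi[\KK]\cdot e_\xi[P\otimes L]\ \in\ \xi\cdot\cR_D(\PP_P)[\xi].
\]
\end{lemma}

\begin{proof}
Consider the smooth projective variety $\overline Y=\rM^+_{Q^N\oplus P}(v)$. Its points are sheaves $F\in\fM$ with maps $s:Q^N\to F$ and $t:P_b\to F$ which together form a stable pair. Let $\Gm$ act by scaling $t$. On $[\overline Y/\Gm]$ there is a universal complex
\[
T=[Q^N\oplus(P\otimes L)\to F],
\]
where $L$ is a line bundle pulled back from $B\Gm$.

At a fixed point, $\Gm$ acts on $F$. The images of $s$ and $t$ lie in the weight spaces of weights $0$ and $1$, respectively, and by stability there are no other weights. So the fixed locus is the disjoint union of the spaces
\[
Z_w=\rM^+_{Q^N}(v-w)\times\rM^+_P(w),\qquad w\in W.
\]
On $Z_w$ we have $T=\KK'\oplus(\II\otimes L)$, where $\KK'$ and $\II$ are the two universal pairs. The tangent space is built from $T_bS$, $\Ext^1(F,F)$ and $\Hom(Q^N\oplus(P_b\otimes L),F)$, so all normal weights are $\pm1$.

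The locus $Z_0$ is $\{t=0\}$, and its normal bundle $V_P$ has a single weight. Hence, in one of the two Bia\l ynicki-Birula decompositions (\cite{BB73}), $Z_0$ is its own attracting set. The open set $U=\{t\ne0\}$ is the union of the remaining strata. We claim that
\begin{equation}\label{eqn:inj}
\cR_D([U/\Gm])\longrightarrow\prod_{w\ne0}\cR_D(Z_w)[\ell]
\end{equation}
is injective. The argument is that of Atiyah and Bott (\cite{AB83}), which applies by Lemma \ref{lem:formal}. Add the strata one at a time, so that each new stratum is closed in the open set built so far. A class which vanishes on the previous open set is pushed forward from a class $a$ on the new stratum. This stratum is an affine bundle over a fixed component. The restriction of the push-forward to that component is $a$ times an Euler class. The Euler class is a polynomial in $\ell$ with leading coefficient $\pm1$, so it is not a zero divisor. This proves the claim.

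Now let $w\ne0$ and $k\ge\chi[T]$. On $Z_w$,
\[
c_k[T]=\sum_i c_i[\II\otimes L]\cdot c_{k-i}[\KK'].
\]
The terms with $i>\chi[\II]$ vanish in $\cR$, by \eqref{eqn:twist}. In the other terms $k-i\ge\chi[\KK']$. By Lemma \ref{lem:pairs} and \eqref{eqn:N},
\[
\chi[\KK']-\dim\rM^+_{Q^N}(v-w)=N\chi(Q,w)-\chi(v-w,w)\ge D,
\]
so these terms vanish in $\cR_D$. By \eqref{eqn:inj}, $c_k[T]=0$ in $\cR_D([U/\Gm])$ for all $k\ge\chi[T]$. In other words, $e_\xi[T]$ is a polynomial divisible by $\xi$.

The open substack of $[U/\Gm]$ on which $(F,s)$ is itself a stable pair is $\PP_P$. On it, $e_\xi[T]=e_\xi[\KK]\,e_\xi[P\otimes L]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Surjectivity is Lemma \ref{lem:diagA}. Let $f\in I$ be homogeneous and take $D>\deg f$. The Mumford classes of the $P^j$ vanish in $\cR_D$, since they are those of the pairs with $w=0$. By Lemmas \ref{lem:three} and \ref{lem:master}, Proposition \ref{prop:key} applies to $\cR_D$ with $\omega=\xi^{-1}e_\xi[\KK]$. Since
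\[
\int_Y\Res\omega=\int_Yc_n[\KK]=1,
\]
we obtain $f=0$ in $\cR_D(\mathrm{pt})$, and hence in $\cR(\mathrm{pt})$.
\end{proof}

\section{Chow ring of $\fM$ in case (B)}\label{sec:B}

Assume (B). By \cite{Muk84}, $\rM$ is a smooth projective variety of dimension $2-\chi(v,v)$ with a symplectic form, and $\fM\to\rM$ is a $\Gm$-gerbe.

Let $\cT$ be a finite set of test bundles. Choose a test bundle $Q$ over a point such that
\begin{equation}\label{eqn:Q}
\rho:=\chi(Q,v)>0,\qquad \Ext^2(Q,P_b)=0\quad\text{for all }P\in\cT\text{ and all }b.
\end{equation}
A sufficiently negative twist of any nonzero vector bundle will do. The space $Y=\rM^+_Q(v)$ is a $\PP^{\rho-1}$-fibration over $\rM$. Its universal pair $\II=[Q\to F]$ satisfies $\chi[\II]=\dim Y-1$. It is not a test family, because $\Ext^1(\II,F')=\Hom(F',F)^*$ is nonzero when $F'\cong F$.

\subsection{Construction of the test families}

\begin{lemma}\label{lem:extension}
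For $P\in\cT$, let $\PP_P$ be the bundle of one-dimensional quotients $V_P\to L$. There is a test family $T_P$ over $\PP_P$ which fits into an exact triangle
\[
P\otimes L\to T_P\to\II.
\]
\end{lemma}

\begin{proof}
Since $K_S$ is trivial, relative Serre duality turns $V_P\to L$ into a morphism $\varphi:F\to P\otimes L[2]$ on $\PP_P\times S$. It is nonzero on every fiber. By Jouanolou's device (\cite{Jou73}), there is a torsor $\widetilde\PP\to\PP_P$ under a vector bundle whose total space is affine. By \eqref{eqn:Q} and affineness, $\Ext^2_{\widetilde\PP\times S}(Q,P\otimes L)=0$. So, on $\widetilde\PP\times S$, the map $\varphi$ factors through $F\to\II[1]$. This gives a map $\II\to P\otimes L[1]$, and hence the triangle.

Fix a point of $\widetilde\PP$ and a sheaf $F'\in\fM$. By Lemma \ref{lem:pairs}, the only group $\Ext^i(T_P,F')$ with $i\ne0$ which can be nonzero is
\[
\Ext^1(T_P,F')=\mathrm{coker}\big(\Hom(P,F')\xrightarrow{\ \circ\,\varphi\ }\Ext^2(F,F')\big).
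\]
The Serre dual of this map is $\Hom(F',F)\to\Hom(F',P[2])$, $\psi\mapsto\varphi\psi$. It is injective, because a nonzero $\psi$ is an isomorphism and $\varphi\ne0$. So the cokernel vanishes.
\end{proof}

\subsection{The diagonal}
The following is a variant of Markman's formula for the diagonal (\cite{Mar02}). It needs no universal sheaf on $\rM$.

\begin{lemma}\label{lem:diagB}
For every $a\in h^*(\rM)$, the element $\int_Ya\cdot\Res e_\xi[\II]$ of $\Lambda$ evaluates to $\rho\,a\in h^*(\fM)$.
\end{lemma}

\begin{proof}
Let $F'$ be the universal sheaf on $\fM$. On $Y\times\fM$, represent $K=\RHom(\II,F')$ by a complex of vector bundles $K_0\to K_1$. Its cokernel is the relative sheaf $\Ext^2(F,F')$, whose fibers have dimension at most one. By relative duality, this sheaf becomes invertible after a base change if and only if there is locally a fiberwise nonzero map $F'\to F$, that is, an isomorphism. So the cokernel is a line bundle $\mathcal L$ on $Z=Y\times_\rM\fM$, and $F'=F\otimes\mathcal L$ on $Z$.

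On the bundle $\PP$ of lines in $K_1^\vee$, the map $\cO(-1)\to K_0^\vee$ is a section of $K_0^\vee(1)$. Its zero scheme is $Z$, with $\cO(1)|_Z=\mathcal L$. The top Chern class of $K_0^\vee(1)$ pushes forward to $c_{\dim Y}(K^\vee)$ on $Y\times\fM$. We compute this class by the excess intersection formula (\cite[Section 6.3]{Ful98}).

In $\rK(Y)$ we have $\Hom(Q,F)=T_{Y/\rM}+1$ and $\RHom(F,F)=2-T_\rM$. Therefore, on $Z$,
\[
K^\vee(1)=\Omega_{Y/\rM}+\Omega_\rM-1,\qquad N_{Z/\PP}=K_1^\vee(1)-1+T_\rM.
\]
Since $\Omega_\rM\cong T_\rM$, the excess bundle has class $K_0^\vee(1)-N_{Z/\PP}=\Omega_{Y/\rM}$. As $\dim\rM$ is even, we obtain
\[
c_{\dim Y}(K)=i_*\,c_{\rho-1}(T_{Y/\rM}),
\]
where $i$ is the inclusion of $Z$ in $Y\times\fM$. The left side is the evaluation of $\Res e_\xi[\II]$. The lemma follows, because $c_{\rho-1}(T_{\PP^{\rho-1}})$ has degree $\rho$.
\end{proof}

\begin{theorem}\label{thm:B}
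Assume {\rm(B)}, and take $\cT=\{P^0,P^1,P^2\}$. Let $\cR$ be the quotient of $\Lambda$ by the Mumford classes of the six families $P^j$ and $T_{P^j}$. Then evaluation induces an isomorphism $\cR(\mathrm{pt})\cong h^*(\fM)$. In particular, $I=J$.
\end{theorem}

\begin{proof}
The line bundle $\det\Hom(Q,F')$ has weight $\rho\ne0$ on the gerbe $\fM$, so $h^*(\fM)=h^*(\rM)[c_1[Q](F')]$. Surjectivity now follows from Lemma \ref{lem:diagB}.

Put $\omega=e_\xi[\II]$. By Lemma \ref{lem:extension}, $\omega\cdot e_\xi[P\otimes L]=e_\xi[T_P]$, which is a polynomial over $\cR(\PP_P)$ for each $P\in\cT$. Lemma \ref{lem:diagB} with $a=1$ gives $\int_Y\Res\omega=\rho$. By Lemma \ref{lem:three} and Proposition \ref{prop:key}, $\rho f=0$ in $\cR(\mathrm{pt})$ for every $f\in I$.
\end{proof}

\section{Integral coefficients}\label{sec:Z}

Let $S$ be a rational or a K3 surface. Its topological K-group is free, with a basis $\epsilon_1,\dots,\epsilon_b$. Put
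\[
\Lambda_\ZZ=\ZZ\big[\,c_k[\epsilon_i]\ :\ k\ge1,\ 1\le i\le b\,\big],\qquad \Lambda_\ZZ(B)=h^*(B)\otimes\Lambda_\ZZ.
\]
In this section $h^*$ is the integral Chow ring if $S$ is rational, and integral cohomology if $S$ is a K3 surface.

A perfect complex $T$ on $B\times S$ has a K\"unneth decomposition $\sum t_i\boxtimes\epsilon_i$. For a K3 surface we take it in topological K-theory. For a rational surface it holds in algebraic K-theory, because $S$ has a full exceptional collection of line bundles (\cite{HP11}). Define $c_k[T]$ by the universal integral formulas for the Chern classes of $\sum t_i^\vee\otimes\RHom(\epsilon_i,\FF)$. The definitions of $I$, $J$ and $\cR$ are as before. The proofs of Proposition \ref{prop:key} and Lemmas \ref{lem:diagA} and \ref{lem:diagB} involve no division. The same is true, for Chow groups, of Lemmas \ref{lem:formal} and \ref{lem:master}.

\begin{theorem}\label{thm:Zrational}
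Let $S$ be rational and assume {\rm(A)}. Let $P_1,\dots,P_b$ be test bundles over a point which form a basis of $\rK(S)$. Then $\rA^*(\fM,\ZZ)$ is the quotient of $\Lambda_\ZZ$ by the Mumford relations of the universal pairs on $\rM^+_{P_i}(w)$, for $1\le i\le b$ and $w\in W$.
\end{theorem}

\begin{proof}
Such bases exist: twist a full exceptional collection of line bundles. The classes $c_k[P_i]$ generate $\Lambda_\ZZ$, which replaces Lemma \ref{lem:three}. The rest of the proof of Theorem \ref{thm:A} is unchanged.
\end{proof}

\begin{theorem}\label{thm:ZK3}
Let $S$ be a K3 surface and assume {\rm(B)}. If $\chi(\epsilon,v)=1$ for some algebraic class $\epsilon\in\rK(S)$, then $\rH^*(\fM,\ZZ)\cong\Lambda_\ZZ/J$.
\end{theorem}

\begin{proof}
The elements expressed by some finite set of test bundles form a graded subring $\Lambda'\subset\Lambda_\ZZ$. We first show that $\Lambda'=\Lambda_\ZZ$.

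Let $\cI$ be the universal ideal sheaf on $S^{[n]}\times S$. As in Lemma \ref{lem:three}, it has a resolution by test bundles. So $\int_{S^{[n]}}\gamma\,c_k[\cI]\in\Lambda'$ for all $\gamma$ and $k$. Write $\cI=\sum t_i\boxtimes\epsilon_i$, with $\epsilon_1=\cO_S$ and the other $\epsilon_i$ of rank zero. Then $c_1(t_1)=0$. By \cite[Theorem 1]{Mar07}, the classes $c_k(t_i)$ generate $\rH^*(S^{[n]},\ZZ)$. By G\"ottsche's formula (\cite{Got90}), this ring has, in degrees at most $n/2$, the Hilbert function of a polynomial ring with $23$ generators of degree one and $24$ of each higher degree. So $c_1(t_1)=0$ generates all relations in that range.

Consequently, in bounded degree, every integral linear functional on the polynomial ring in the remaining $c_k(t_i)$ has the form $\int_{S^{[n]}}\gamma\cdot(-)$ for $n\gg0$. Let $\epsilon'$ be a topological class of rank zero, and let $I_Z$ be a member of $\cI$. Take the functionals given by the topological family $I_Z+(\cO(-1)-1)\boxtimes\epsilon'$ on a projective space with hyperplane class $\eta$. Let $x_i$ be formal Chern roots of $c[\epsilon']$. We find that $\Lambda'$ contains the classes $c_k[I_Z]$ and the homogeneous components of the coefficients in $\eta$ of
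\[
\prod_i\frac{1+x_i+\eta}{1+x_i}=(1+\eta)^{\chi[\epsilon']}\prod_i\Big(1-\frac{\eta}{1+\eta}\cdot\frac{x_i}{1+x_i}\Big).
\]
Hence it contains the components of the elementary symmetric functions of the $x_i/(1+x_i)$. The lowest component of the $k$-th such function is $c_k[\epsilon']$. Since $I_Z$ and the classes of rank zero span the K-group, $\Lambda'=\Lambda_\ZZ$.

Now let $f\in I$ and choose $\cT$ expressing it. Choose finitely many bundles $Q$ which span the algebraic classes in the topological K-group and satisfy \eqref{eqn:Q}. The numbers $\rho=\chi(Q,v)$ have greatest common divisor $1$. For each of them, the proof of Theorem \ref{thm:B} gives $\rho f\in J$. Hence $f\in J$. In the same way, Lemma \ref{lem:diagB} shows that the image of $\Lambda_\ZZ$ contains $\rH^*(\rM,\ZZ)$. Finally, the line bundle $\det\RHom(\epsilon,F')$ has weight one, so $\fM\cong\rM\times B\Gm$ and $c_1[\epsilon]$ is the remaining generator.
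\end{proof}

\section{Sheaves supported on curves}\label{sec:curves}

\subsection{The projective plane}\label{ssec:plane}
We recall the following facts about the Bridgeland stability conditions on $\PP^2$ with central charge $Z_{s,t}=-\int e^{-(s+it)H}ch$ (\cite[Sections 6--8]{ABCH13}, \cite[Section 4]{BMW14}, \cite[Sections 6--7]{Woo13}).
\begin{enumerate}
\item The walls for the Hilbert polynomial $dm+\chi$ are semicircles with center $(\chi/d-3/2,0)$. Outside all walls, the semistable objects are the semistable sheaves, and their subobjects of the same phase are the tight subsheaves.
\item A destabilizing subobject $A$ has nonzero rank and remains a subobject along its wall. Thus $0\le c_1(A)-s\,r(A)\le d$ along the wall, whose radius is therefore at most $d/2$.
\item If $(s+1)^2+t^2<1$, then the stability condition is, up to a shift of phases, King's stability with respect to $Z_{s,t}$ on the category of complexes
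\[
U_0\otimes\cO(-2)\to U_1\otimes\cO(-1)\to U_2\otimes\cO.
\]
\end{enumerate}

Let $\chi>d(d+1)/2$. Then $(s,t)=(-1,1/\sqrt2)$ lies outside the walls of all the classes $\frac knv$ with $1\le k\le n$. At this point a complex with dimension vector $(b_0,b_1,b_2)$ has central charge
\[
-\tfrac14(b_0+b_1+b_2)+\tfrac{i}{\sqrt2}(b_2-b_0).
\]
So the semistable sheaves of class $\frac knv$ are the complexes of dimension vector $\frac kn(\chi-d,2\chi-d,\chi)$ all of whose subcomplexes satisfy $\sum\theta_jb_j\ge0$, where
\[
(\theta_0,\theta_1,\theta_2)=(d-4\chi,\ -d,\ 4\chi-3d).
\]
Moreover $U_j=\RHom(P_j,F)$ for $(P_0,P_1,P_2)=(\cO(1),T_{\PP^2}(-1),\cO)$. These three test bundles form a basis of $\rK(\PP^2)$.

Fix $k$ and $i$. Form a graph whose vertices are the variables in $Y_0\sqcup Y_1\sqcup Y_2$ and one more vertex $0$. Draw three arrows from each element of $Y_0$ to each element of $Y_1$, three from each element of $Y_1$ to each element of $Y_2$, and one from $0$ to each element of $Y_i$. To an arrow $a$ attach the linear form $l_a=(\text{head})-(\text{tail})$ and a general rational number $m_a$. Call a spanning tree $\tau$ \emph{stable} if, for small $\varepsilon>0$, the form $\sum_j(\theta_j+\varepsilon)\sum_{y\in Y_j}y$ is a positive combination of the $l_a$ with $a\in\tau$. Let $y(\tau)$ be the point at which $l_a+m_a=0$ for all $a\in\tau$.

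For a homogeneous polynomial $g$ of degree $|Y_i|+(kd/n)^2$, symmetric in each $Y_j$, put
\begin{equation}\label{eqn:trees}
\int_{k,i}g:=\frac1{|Y_0|!\,|Y_1|!\,|Y_2|!}\sum_{\tau\ \mathrm{stable}}
\left.\frac{g\cdot\delta\cdot\prod_{y\in Y_0,\,y'\in Y_2}(y'-y)^6}{\prod_{a\notin\tau}(l_a+m_a)}\right|_{y(\tau)}.
\end{equation}
Here $\delta$ is the product of $y-y'$ over all ordered pairs of distinct variables in the same $Y_j$. In all other degrees, put $\int_{k,i}g=0$.

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Apply Theorem \ref{thm:Zrational} to $P_0,P_1,P_2$. The relations for $w=0$ reduce $\Lambda_\ZZ$ to the ring of symmetric polynomials in the Chern roots $X_j$ of $U_j$.

Let $w=\frac knv$, and let $Y_j$ be the Chern roots of the bundle $U_j'=\Hom(P_j,G)$ on $\rM^+_{P_i}(w)$. This space is open in a vector bundle over the stack of class $w$. By Theorem \ref{thm:Zrational} for $w$, its Chow ring is generated by the symmetric polynomials in the $Y_j$. The complex $\RHom(G,F)$ has the three terms
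\[
\bigoplus_j\Hom(U'_j,U_j),\qquad \Hom(U_0',U_1)^3\oplus\Hom(U_1',U_2)^3,\qquad\Hom(U_0',U_2)^6.
\]
Hence $e_\xi[\II]=\Omega_{k,i}$.

It remains to identify \eqref{eqn:trees} with integration over $\rM^+_{P_i}(w)$. Drop the condition that the two differentials compose to zero. This gives a smooth projective moduli space of quiver representations with a vector in $U_i'$, stable for the character $(\theta_j+\varepsilon)_j$. In it, $\rM^+_{P_i}(w)$ is the zero scheme of a section of $\Hom(U'_0,U'_2)^6$. The section is transverse because $\Ext^2(G,G)=0$. By abelianization (\cite{ES89}, \cite[Theorem B]{Mar00}), an integral over the quiver moduli space equals the integral over the quotient by the maximal torus, after the integrand is multiplied by $\delta$ and divided by the order of the Weyl group. That quotient is a smooth projective toric variety whose fixed points are the stable spanning trees. The localization formula, with equivariant parameters $m_a$, gives \eqref{eqn:trees}.

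If $n=1$, then $\bigotimes_j(\det U_j)^{a_j}$ has weight one. It splits $\fM(d,\chi)$ as $\rM(d,\chi)\times B\Gm$, which gives the last assertion.
\end{proof}

\subsection{K3 surfaces}
Let $S$ be a K3 surface, and let $|C|\cong\PP^g$ be a complete linear system all of whose members are integral. Let $v$ have rank zero and first Chern class $C$. Then (B) holds. Take $Q=\cO(-m)$ as in \eqref{eqn:Q}, and put $j=\chi(Q,v)+g-1$. On $S^{[j]}\times|C|\times S$, define the K-classes
\[
\II=Q\otimes\big(\cI\otimes\cO_{|C|}(1)\otimes\cO_S(C)\big)^\vee,\qquad F=Q-\II.
\]
Evaluation depends only on Chern characters, so $f(F_\xi)$ makes sense on $S^{[j]}\times|C|$.

\begin{corollary}\label{cor:K3curves}
The ring $\rA^*(\fM)_\QQ$ is the quotient of $\Lambda$ by the span of the elements
\[
\int_{S^{[j]}\times|C|}c_j\big(\cO_S(C)^{[j]}\boxtimes\cO_{|C|}(1)\big)\cdot\Res\Big(e_\xi[\II]\,\big(f-f(F_\xi)\big)\Big),\qquad f\in\Lambda.
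\]
\end{corollary}

\begin{proof}
By \cite[Proposition B.8]{PT10}, $Y=\rM^+_Q(v)$ is the relative Hilbert scheme of $j$ points on the universal curve. The pair attached to $Z\subset C'$ is $Q\otimes I_Z(C')^\vee$. Thus $Y$ is the zero scheme of a section of $\cO_S(C)^{[j]}\boxtimes\cO_{|C|}(1)$, of the expected dimension $j+g$, and the displayed expression is an integral over $Y$. It lies in $J$ by \eqref{eqn:conclusion} and the proof of Theorem \ref{thm:B}. For $f\in I$ it equals $\chi(Q,v)f$.
\end{proof}

\subsection{A counterexample}

\begin{proposition}\label{prop:counter}
Let $S$ be the blow-up of $\PP^2$ at nine very general points, and let $C$ be its anticanonical curve. Let $v$ be the class of a line bundle of degree one on $C$. Then all members of $\fM$ are stable, and $\rM$ is smooth and projective. In cohomology, $J\ne I$.
\end{proposition}

\begin{proof}
The linear system $|-K_S|$ consists of the single smooth elliptic curve $C$. So $\rM=\Pic^1(C)\cong C$. Let $F$ be a universal sheaf. Since $S$ is rational, the descendent rings for Chow groups and for cohomology are the same polynomial ring.

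Let $E_1,E_2$ be two of the exceptional curves, meeting $C$ at $p_1,p_2$. Put
\[
f=c_1[\cO(E_2-E_1)]-c_1[\cO]\in\Lambda^1.
\]
Then $f(F)=c_1(F_{p_1})-c_1(F_{p_2})$ is the class $p_1-p_2$ in $\Pic(\rM)_\QQ$. It has degree zero, so $f\in I$ in cohomology. It is not zero, because the points are very general. It therefore suffices to show that every cohomological Mumford relation of degree one holds in $\Pic(\rM)_\QQ$.

There are no nonzero relations of degree zero. So the Mumford relations of degree one are spanned by the elements $\int_B\gamma\,c_k[T]$ with $\gamma\in\rH^*(B,\QQ)$. Write $c_k[T]=\sum a_j\otimes f_j$, with $a_j\in\rA^*(B)_\QQ$ and homogeneous $f_j\in\Lambda$. The relation is
\[
\sum_{\deg f_j=1}\Big(\int_B\gamma\,a_j\Big)f_j.
\]
The intersection pairing is perfect on Hodge classes, so we may assume that $\gamma$ is a Hodge class. Lift it to rational Deligne cohomology. On $B\times\rM$ we have $\sum a_j\times f_j(F)=0$ in the Chow ring, hence in Deligne cohomology. Multiply by the lift of $\gamma$ and push forward to $\rH^2_{\mathcal D}(\rM,\QQ(1))=\Pic(\rM)_\QQ$. The terms with $\deg f_j\ge2$ vanish because $\rM$ is a curve. Those with $\deg f_j=0$ vanish because $\rH^2_{\mathcal D}(\mathrm{pt},\QQ(1))=0$. What remains is the given relation, now in $\Pic(\rM)_\QQ$.
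\end{proof}

\end{document}
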